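\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\bs}{\pmb s}
\newcommand{\bx}{\pmb\xi}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\om}{\hat\omega^*_{\bs}}

\begin{document}

\title{Weighted uniform exponents on analytic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kleinbock, Moshchevitin and Weiss found totally irrational vectors with large weighted uniform exponents on analytic submanifolds of $\R^n$ of dimension at least two. We treat curves. For every choice of weights there is $c>0$ with the following property: an analytic curve which lies in no rational hyperplane, and along which a coordinate of maximal weight varies, contains totally irrational vectors with weighted uniform exponent at least $n+c$. Exceptions occur only for equal weights, and they are the lines defined over real number fields of degree $(n+1)/2$. In the plane we determine the best possible exponent when one weight is at least twice the other.
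\end{abstract}

\maketitle

\section{Introduction}

\subsection{Weighted singular vectors}
Let $n\ge2$, and let $\bs=(s_1,\dots,s_n)$ be a vector of positive weights with sum $1$. Write $\langle x\rangle$ for the distance from $x$ to $\Z$. By Minkowski's theorem, for every $\bx\in\R^n$ and $t>1$ the system
\begin{equation}\label{dir}
\langle \pmb q\cdot\bx\rangle\le t^{-n},\qquad |q_j|\le t^{ns_j}\quad(1\le j\le n)
\end{equation}
has a nonzero solution $\pmb q\in\Z^n$. The vector $\bx$ is {\sl $\bs$-singular} if for every $\varepsilon>0$ the system remains soluble for all large $t$ when $t^{-n}$ is replaced by $\varepsilon t^{-n}$. The {\sl weighted uniform exponent} $\om(\bx)\ge n$ is the supremum of those $\omega$ for which it remains soluble for all large $t$ when $t^{-n}$ is replaced by $t^{-\omega}$. Thus $\om(\bx)>n$ implies that $\bx$ is $\bs$-singular. The exponent is infinite on every rational affine hyperplane, so one looks for {\sl totally irrational} vectors, those lying in no such hyperplane.

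\subsection{The theorem of Kleinbock, Moshchevitin and Weiss}
Totally irrational singular vectors were discovered by Khintchine \cite{Kh}. An abstract form of his construction gives the following, see \cite[Theorems 1.1 and 1.7]{KMW}.

\begin{thmA}
Suppose that a connected real analytic submanifold $\cS\subset\R^n$ has dimension at least $2$ and lies in no rational hyperplane. Then, for any $\bs$, it contains uncountably many totally irrational $\bx$ with $\om(\bx)=\infty$.
\end{thmA}

This was extended to many weights at once by Kleinbock, Moshchevitin, Warren and Weiss \cite{KMWW} and by Datta and Tamam \cite{DT}. For self-similar sets see Kim and Park \cite{KP}. The proof of Theorem A moves a point inside the intersection of $\cS$ with a rational hyperplane, which cannot be done when $\cS$ is a curve.

\subsection{Approximation on curves}
The conclusion of Theorem A is in fact false for curves. For equal weights, Davenport and Schmidt \cite{DS} showed that the exponent is at most $(3+\sqrt5)/2$ at totally irrational points of the parabola. Roy showed that this value is attained, first on the parabola \cite{R1} and then on all rational conics \cite{R2}. Recently Moshchevitin \cite{Mo} found totally irrational points with exponent greater than $2$ on the graph of every rational polynomial of degree at least $3$. These results concern equal weights and use the arithmetic of the particular curve.

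Some curves have to be excluded. Call a line in $\R^n$ {\sl exceptional} if it lies in no rational hyperplane and is defined over a real number field of degree $(n+1)/2$. An example is $\{(\sqrt2,x,\sqrt2x)\}\subset\R^3$. Such lines are known to obstruct equidistribution in the space of lattices, by work of Shi and Weiss \cite{SW} and of Shah and Yang \cite{SY}.

\subsection{The main result}
We consider manifolds $\cS$ such that
\begin{equation}\label{hyp}
\text{some coordinate of maximal weight is not constant on }\cS.
\end{equation}
For $\dim\cS>0$ this is automatic if the weights are equal. It holds for all weights if $\cS$ is not parallel to a coordinate hyperplane.

\begin{theorem}\label{main}
For every $\bs$ there is $c(\bs)>0$ with the following property. Let $\cS\subset\R^n$ be a connected real analytic curve which satisfies \eqref{hyp} and lies in no rational hyperplane. If the weights are equal, assume also that $\cS$ lies in no exceptional line. Then every arc of $\cS$ contains continuum many totally irrational $\bx$ with
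$$\om(\bx)\ge n+c(\bs).$$
\end{theorem}

There is no curvature assumption and no Diophantine assumption on the affine span of $\cS$, and the constant does not depend on the curve. Since the gain is a power of $t$, the vectors are singular for all weights in a neighborhood of $\bs$ simultaneously. Combining the theorem with Theorem A and Proposition \ref{exc} below gives

\begin{corollary}
For a connected real analytic submanifold $\cS\subset\R^n$ satisfying \eqref{hyp}, the following are equivalent:
\begin{itemize}
\item[(a)] $\cS$ contains a totally irrational $\bs$-singular vector;
\item[(b)] $\cS$ contains uncountably many totally irrational vectors $\bx$ with $\om(\bx)\ge n+c(\bs)$;
\item[(c)] $\cS$ lies in no rational hyperplane and, if the weights are equal, in no exceptional line.
\end{itemize}
\end{corollary}

\subsection{Optimality of exponents}
In the plane we can give the best exponent for a range of weights. Let $\om(\cS)$ be the supremum of $\om(\bx)$ over totally irrational $\bx\in\cS$.

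\begin{theorem}\label{plane}
Let $n=2$ and $s_1>s_2$. Let $\cS$ be the graph of a real analytic function on an interval.
\begin{itemize}
\item[(i)] If $\cS$ lies in no rational line, then $\om(\cS)\ge4s_1$.
\item[(ii)] If $s_1\ge2s_2$, then $\om(\cS+(0,\beta))=4s_1$ for almost every $\beta\in\R$.
\end{itemize}
\end{theorem}

The next statement shows that neither of the two extra assumptions in Theorem \ref{main} can be dropped.

\begin{proposition}\label{exc}
In each of the following cases $\cS$ contains no totally irrational $\bs$-singular vector.
\begin{itemize}
\item[(i)] The weights are equal and $\cS$ is an exceptional line.
\item[(ii)] $\cS=\{(\alpha_2,\dots,\alpha_k,x,\alpha_2x,\dots,\alpha_kx):x\in\R\}$, where $1,\alpha_2,\dots,\alpha_k$ is a basis of a real number field, the first $k-1$ weights equal $s$, and the last $k$ weights equal $s'\le s$.
\end{itemize}
\end{proposition}

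By (i), an exceptional line satisfies $\om(\cS)\le n^2\max_j s_j$ for every $\bs$. So for odd $n$ the constant $c(\bs)$ must tend to zero as the weights become equal. We do not determine the best $c(\bs)$ outside the range of Theorem \ref{plane}, and we do not classify the curves violating \eqref{hyp}.

\section{Rational hyperplane sections of a curve}\label{sec2}

In \S\S\ref{sec2}--\ref{sec4}, $\cS$ and $\bs$ are as in Theorem \ref{main}. Permuting coordinates and passing to a subarc, we may assume that $s_1\ge\dots\ge s_n$ and that the arc is $f(I)$. Here $I$ is a compact interval, $f=(f_1,\dots,f_n)$ is analytic near $I$, and $f_1(x)=x$. Constants implied by $\ll$ and $\asymp$ may depend on $f$ and $\bs$, and $|\cdot|$ is the Euclidean norm.

Put $N=n+1$. For $u=(u_0,\dots,u_n)\in\R^N$ write $u(x)=u_0+\sum u_jf_j(x)$, and let $\one=(1,0,\dots,0)$. Since $\cS$ lies in no rational hyperplane, this identifies $\Gamma=\Q^N$ with a space of functions on $I$. For a field $K\subset\R$, the spaces $Kw$ and $K\Gamma$ are understood as spaces of functions. Set
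$$\sigma_0=1,\qquad\sigma_j=s_j/s_1,\qquad\nu=\sigma_1+\dots+\sigma_n=1/s_1.$$
Call the $j$th coordinate {\sl light} if $\sigma_j<1$. Let $\Gamma_1\subset\Gamma$ consist of the vectors whose light coordinates vanish. It contains the functions $1$ and $x$.

\subsection{Points on two hyperplanes}
Let $V\subset\mathbb P^n(\C)$ be the smallest algebraic set defined over $\overline\Q$ which contains all points $(1:f(x))$. By analyticity $V$ is irreducible, and for all but countably many $x$ the field $\Q(f(x))$ has transcendence degree $\dim V$. Since $V$ is stable under complex conjugation, it is defined over a real number field $K_0$. Call a pair $(w,u)\in\R^{2N}$ {\sl proper} if $\dim(V\cap\{w=u=0\})\le\dim V-2$.

\begin{lemma}\label{count}
Let $\dim V\ge2$ and $\varepsilon>0$. The number of $x\in I$ such that $w(x)=u(x)=0$ for some proper pair $(w,u)\in\Z^{2N}$ of norm at most $H$ is $O_\varepsilon(H^\varepsilon)$.
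\end{lemma}

\begin{proof}
We use the following result of Pila and Wilkie \cite{PW}, see \cite[Theorems 1.2 and 1.3]{BD}. Consider a family of subsets of $[-1,1]^e$ with empty interior, definable in the o-minimal structure $\R_{\rm an}$. Then the rational points of height at most $H$ in any member lie on $O_\varepsilon(H^\varepsilon)$ hypersurfaces of degree $O_\varepsilon(1)$, uniformly in the family.

We prove the bound for pairs lying in an algebraic set $Y\subset\C^{2N}$ of dimension $e$, uniformly over $Y$ of bounded degree, by induction on $e$. By o-minimality the number of zeros of a nonzero $w\in\Gamma$ in $I$ is uniformly bounded, which settles the case $e=0$. For $e>0$ we may assume that $Y$ is irreducible and contains a proper integer pair. We may also assume that $Y$ is defined over $\Q$, since otherwise its rational points lie in its intersection with a conjugate.

The set $I_Y$ of common zeros of all pairs in $Y$ has bounded size. Let $Z$ be the set of real proper pairs in $Y$ with a common zero in $I\smallsetminus I_Y$, and let $p:Y\to\C^e$ be a dominant coordinate projection. We claim that $p(Z)$ has empty interior in $\R^e$.

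Otherwise, by definable choice, there are an open box, over which $p$ has finite fibers, and continuous maps $y(\cdot)$, $x(\cdot)$ on it such that $y(z)\in Z$, $p(y(z))=z$, and $x(z)\notin I_Y$ is a common zero of $y(z)$. The points $y(z)$ are Zariski dense in $Y$, so $x(\cdot)$ is not constant. Hence it is not constant on some segment along which $e-1$ coordinates are fixed rational numbers. Choose $z$ on this segment so that $\Q(f(x(z)))$ has transcendence degree $\dim V$. The field $\Q(y(z))$ has transcendence degree at most $1$. Since $y(z)$ is proper, $f(x(z))$ has transcendence degree at most $\dim V-2$ over it. This contradiction proves the claim.

Now apply the quoted result to the sets $H^{-1}p(Z)\cap[-1,1]^e$, $H\in\mathbb N$, which belong to one definable family. The integer points of $Z$ of norm at most $H$ lie in $O(H^{\varepsilon/2})$ algebraic subsets of $Y$ of dimension less than $e$ and bounded degree. The induction hypothesis with $\varepsilon/2$ finishes the proof.
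\end{proof}

\begin{proposition}\label{structure}
There are a real number field $K$ and a residue class $\cC=w_*+M\Z^N$, not containing $0$, such that the spaces $W_w=\Gamma\cap Kw$ have the following properties.
\begin{itemize}
\item[(i)] $\Gamma+Kw=K\Gamma$ for all $w\in\cC$.
\item[(ii)] Either $W_w\cap\Gamma_1=0$ for all $w\in\cC$ {\rm(type I)}, or $W_w\cap\Gamma_1\ne0$ and $\Gamma_1+Kw=K\Gamma$ for all $w\in\cC$ {\rm(type II)}.
\item[(iii)] For every $\varepsilon>0$, only $O_\varepsilon(H^\varepsilon)$ points $x\in I$ satisfy $w(x)=u(x)=0$ for some $w\in\cC$ and $u\in\Z^N\smallsetminus W_w$ with $|w|,|u|\le H$.
\end{itemize}
\end{proposition}

\begin{proof}
For a subfield $K\subset K_0$ and $\Gamma'\in\{\Gamma,\Gamma_1\}$, consider the $\Q$-linear map $T_w:K\to K\Gamma/\Gamma'$, $\lambda\mapsto\lambda w$. Call $w\in\Gamma\smallsetminus\{0\}$ generic if each of these finitely many maps has the largest rank possible for $w\in\Gamma$. This holds outside a hypersurface. For generic $w$,
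\begin{equation}\label{tangent}
\lambda\in K,\ \lambda w\in\Gamma'\quad\Longrightarrow\quad\lambda\Gamma\subset\Gamma'+Kw.
\end{equation}
This is a standard property of linear spaces of matrices: if $T_u\lambda$ were outside the image of $T_w$, then $T_{w+\tau u}$ would have larger rank for small rational $\tau\ne0$.

Let $K$ be a minimal subfield with $\Gamma\cap Kw=\Gamma\cap K_0w$ for generic $w$. This condition does not depend on the generic $w$ chosen, so the $\lambda\in K$ with $\lambda w\in\Gamma$ generate $K$. By \eqref{tangent} they preserve $\Gamma+Kw$, which gives (i). The dimension of $W_w\cap\Gamma_1$ is the same for all generic $w$. If $0\ne\lambda w\in\Gamma_1$, then $K\Gamma=\lambda(\Gamma+Kw)\subset\Gamma_1+Kw$. This gives (ii).

If $u\in\Gamma$ equals $\lambda w$ on $V$ with $\lambda\in\C$, then $\lambda\in K_0$, so $u\in W_w$ when $w$ is generic. To choose $\cC$ we distinguish two cases.

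Let $\dim V\ge2$. For $w$ outside a hypersurface, $V\cap\{w=0\}$ is irreducible and spans a hyperplane in the linear span of $V$ \cite[Proposition 18.10]{Ha}. If such a $w$ is generic, then $(w,u)$ is proper for all $u\in\Gamma\smallsetminus W_w$. Every nonzero polynomial is nonvanishing on some residue class, so (iii) follows from Lemma \ref{count}.

Let $\dim V=1$. Let $F(w,u)$ be the Chow form of the union $\widetilde V$ of the conjugates of $V$. It is irreducible over $\Q$. By Hilbert's irreducibility theorem in Schinzel's form \cite{Sc}, there is a residue class $\cC$, avoiding any given hypersurface, such that $F(w,\cdot)$ is irreducible over $\Q$ for all $w\in\cC$. For these $w$, the set $\widetilde V\cap\{w=0\}$ consists of $\deg\widetilde V$ distinct conjugate points. If $u\in\Gamma$ vanishes at one of them, it vanishes at all. Then $u-\lambda w$ has more than $\deg V$ zeros on $V$ for a suitable $\lambda$, and it vanishes on $V$ by B\'ezout's theorem. So the set in (iii) is empty.
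\end{proof}

Put $k=[K:\Q]$ and $d=\dim_KK\Gamma\ge2$. By (i), for $w\in\cC$ the space $W_w$ has codimension $m=k(d-1)$ and dimension $r=N-m$, where
$$1\le r\le k\le m,\qquad 2\le m\le n.$$
In type II we have $m+1\le\dim\Gamma_1\le\nu+1\le N\le2m$. If $\nu+1=2m$, then the weights are equal, $N=2k$ and $K\Gamma=K+Kx$, so $\cS$ lies in an exceptional line. This has been excluded. Hence in type II
\begin{equation}\label{kappa}
0\le\kappa:=\nu-m<m-1,\qquad m<\dim\Gamma_1<2m.
\end{equation}

\subsection{Nearly tangent hyperplanes}
For $w\in\Gamma\smallsetminus\{0\}$ define
$$\Theta(w,x)=\max\{|v'(x)|:v\in\R(W_w\cap\Gamma_1),\ |v|\le1\},$$
where $\R(\cdot)$ denotes the real span in $\R^N$. This is Lipschitz in $x$, uniformly in $w$. In type I it vanishes for $w\in\cC$.

Choose a $K$-basis $g=(g_1,\dots,g_d)$ of $K\Gamma$ such that the coordinate map $\pi:\Gamma\to K^d$ sends $\Z^N$ into $\mathcal O_K^d$. For each embedding $\iota:K\to\C$, extend $\iota\circ\pi$ to an $\R$-linear map $\pi_\iota:\R^N\to\C^d$. Then $v(x)=\pi_\id(v)\cdot g(x)$. For $v\in\R W_w$ each $\pi_\iota v$ is proportional to $\pi_\iota w$, so
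\begin{equation}\label{ratio}
|v'(x)|=|w'(x)|\,\frac{|\pi_\id v|}{|\pi_\id w|},\qquad
\Theta(w,x)\ll\frac{|w'(x)|}{|\pi_\id w|}.
\end{equation}

\begin{lemma}\label{target}
Assume type II and put $B=2n^2+3$. After shrinking $I$, the following holds for all small $\theta>0$ and all $x\in I$. There is a unit vector $z\in\R\Gamma_1$ with $z(x)=0$ and $|z'(x)|\ge\theta^B$, such that $\Theta(u,x)\le\theta$ for every $u\in\Gamma$ having a positive multiple within $\theta^B$ of $z$.
\end{lemma}

\begin{proof}
Let $d\ge3$. In type II we have $K\Gamma_1=K\Gamma$, so $\pi_\id$ maps $\R\Gamma_1$ onto $\R^d$. The vectors $g(x),g'(x)$ are independent because $1,x\in\Gamma$. Hence there is a unit $z\in\R\Gamma_1$ with $z(x)=0$, $|z'(x)|\asymp\theta^2$ and $|\pi_\id z|\asymp1$. Now use \eqref{ratio}.

Let $d=2$, so that $k<\dim\Gamma_1<2k$. Some nonzero $\Q$-linear functional on $K\Gamma$ vanishes on $\Gamma_1$, and it is the trace of a $K$-linear one. So we may choose $g$ such that, writing $\pi=(\pi',\pi'')$, we have $\sum_\iota\pi'_\iota=0$ on $\R\Gamma_1$. Shrink $I$ so that $g_1g_2\ne0$ on it.

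For $\zeta\in K\otimes\R$, the condition $\pi'z=\zeta\pi''z$ consists of $k$ linear equations in $z\in\R\Gamma_1$. By Cramer's rule it has a nonzero solution $z(\zeta)$ which is a polynomial in $\zeta$ of degree at most $k$ with rational coefficients. If $\zeta\in K$ and $z(\zeta)\ne0$, then $\pi''z(\zeta)\ne0$. Thus $P(\zeta)=\prod_\iota\pi''_\iota z(\zeta)$ is a nonzero polynomial of degree at most $k^2$.

Write $\zeta=(\zeta_\id,\zeta')\in\R\times\R^{k-1}$ according to the places of $K$, and take $\zeta_\id=-g_2(x)/g_1(x)$. Shrink $I$ so that some coefficient of $P(\zeta_\id,\cdot)$ does not vanish on it. Then there is $\zeta'$ with $|\zeta'|\le\theta^2$ and $|P(\zeta)|\gg\theta^{2k^2}$. Put $z=z(\zeta)/|z(\zeta)|$. We have $z(x)=0$, $|\pi''_\iota z|\gg\theta^{2k^2}$ for all $\iota$, and $|z'(x)|\asymp|\pi''_\id z|$.

If $u$ is as in the statement and $v\in\R(W_u\cap\Gamma_1)$, then $\pi'_\iota v=(\zeta_\iota+O(\theta^2))\pi''_\iota v$ for all $\iota$. Summing over $\iota$ and using $|\zeta_\id|\asymp1$, we get $|\pi_\id v|\ll\theta^2|v|$. Hence $\Theta(u,x)\ll\theta^2$.
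\end{proof}

\section{The inductive scheme}\label{sec3}

Define
$$h(u)=\max_{0\le j\le n}|u_j|^{1/\sigma_j},\qquad
\psi_x(t)=\min\{|u(x)|:u\in\Z^N,\ 0<h(u)\le t\}.$$
For integer $u$ we have $|u|\ll h(u)$. If $\psi_x(t)\ll t^{-\omega}$ for all large $t$, then $\om(f(x))\ge ns_1\omega$.

Fix a large number $A$, put $\gamma=1/(4A)$, and let $0<c_0\le1$. A {\sl node} of height $Q$ is a pair $(w,x_0)\in\cC\times I$ with $h(w)=Q$ such that:
\begin{itemize}
\item[(N1)] $w(x_0)=0$, $|w'(x_0)|\ge1$ and $\operatorname{dist}(x_0,\partial I)\ge1/Q$;
\item[(N2)] $\Theta(w,x_0)\le Q^{-\gamma}$;
\item[(N3)] every $u\in\Z^N$ with $|u|\le Q^{2A}$ and $u(x_0)=0$ lies in $W_w$.
\end{itemize}
A {\sl bridge} from this node consists of $u\in\cC$, $v\in\Z^N$, a number $T\ge Q^{A/(2n)}$, and a zero $y$ of $v$ with $|y-x_0|\le1/T$. With the notation
$$\rho=|u(y)/u'(y)|,\qquad u^{(i)}=u+iMv\quad(i\in\Z,\ 0\le i\le T^\gamma),$$
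we require:
\begin{itemize}
\item[(B1)] $|v'(y)|\ge1$, $\ |u'(y)|\ge\max(T^{2\gamma}|v|,T^{\sigma_n/2})$, and $T^{-4n}\le\rho\le1/T$;
\item[(B2)] $h(u^{(i)})\le T$ and $\Theta(u^{(i)},x_0)\le T^{-2\gamma}$ for all $i$;
\item[(B3)] $t^\nu\psi_x(t)\le t^{-c_0}$ whenever $Q\le t\le T$ and $|x-y|\le2\rho$.
\end{itemize}

\begin{proposition}\label{scheme}
Let $A$ be large enough in terms of $\bs$. Suppose that every node of sufficiently large height has a bridge. Then for continuum many $x\in I$ the vector $f(x)$ is totally irrational and $\om(f(x))\ge n+ns_1c_0$.
\end{proposition}

\begin{proof}
{\sl A first node.} Fix an interior point $x_*$ of $I$ and a large $T$. In type II, take $z$ from Lemma \ref{target} at $x_*$ with $\theta=T^{-2\gamma}$. In type I, let $z$ be the unit vector proportional to the function $x-x_*$. Choose $u\in\cC$ within $O(1)$ of $Tz/2$. For $0\le i\le T^\gamma$, the function $u+iM\one$ has value $O(T^\gamma)$ and derivative of size $\gg T^{3/4}$ at $x_*$. So it has a zero within $T^{-1/2}$ of $x_*$, at which (N1) and (N2) hold. These zeros are distinct. By Proposition \ref{structure}(iii), only $O(T^{\gamma/2})$ of them violate (N3). Thus there are nodes of arbitrarily large height.

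{\sl Two successors.} Consider a bridge. By (B1), each $u^{(i)}$ has derivative $(1+o(1))u'(y)$ on the interval $|x-y|\le2\rho$. Hence it has a zero $x^{(i)}$ with $\rho/2\le|x^{(i)}-y|\le2\rho$. Also $|v(x^{(i)})|\ge\rho/4$, so $|u^{(j)}(x^{(i)})|\ge\rho/4$ for $j\ne i$. Therefore
$$|x^{(i)}-x^{(j)}|\gg T^{-4n-1}\qquad(i\ne j).$$
The heights $h(u^{(i)})$ lie in $[T^{\sigma_n/3},T]$, so they exceed $Q^2$. The pairs $(u^{(i)},x^{(i)})$ satisfy (N1) and (N2), and as before all but $O(T^{\gamma/2})$ of them satisfy (N3). Choose two of these nodes.

{\sl The limit points.} Repeating this gives an infinite binary tree. A step from a node of height $Q$ moves the point by at most $3Q^{-A/(2n)}$. So along each branch the points converge. If $A$ is large, the limit $x$ of a branch through $x^{(i)}$ satisfies $|x-x^{(i)}|\le T^{-6n}$. In particular distinct branches have distinct limits. For $Q\le t\le h(u^{(i)})$, (B3) gives
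$$\psi_x(t)\le\psi_{x^{(i)}}(t)+O(T^{1-6n})\le2t^{-\nu-c_0}.$$
These ranges cover all large $t$. Finally, $f(x)$ is totally irrational for all but countably many $x$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

We begin with the idea. Near a node, the forms in $W_w$ give good approximations up to some height, and a new form must take over before that height is reached. In type I the inequality of the weights leaves enough room for this. In type II Minkowski's theorem is exactly borderline. There the small angle in (N2) yields one new form $v$ slightly ahead of time. The difficulty is to recover a small angle for the next node. We do so by making the zero of a nearly tangent form $u$ almost coincide with the zero of $v$. This uses Kronecker's theorem and \eqref{kappa}.

\subsection{Preliminaries}
Take $c_0=\gamma/(4nA)$. Fix a node $(w,x_0)$ of height $Q$ and put
$$X=Q^A,\qquad W=W_w,\qquad a(u)=u(x_0),\qquad b(u)=u'(x_0).$$
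Let $\ell\in\R\Gamma_1$ be the vector $(-x_0,1,0,\dots,0)$, so that $a(\ell)=0$ and $b(\ell)=1$.

We will choose constants $C_1,C_2,C_3,A$ in this order, depending only on $\bs$. Then $Q$ is taken large in terms of these and the curve. Exponents written $O(1)$ depend only on $\bs$ and on constants already fixed. They never depend on the constant being chosen, or on $A$. An equality $Y=Q^{O(1)}$ is a two-sided bound.

We use Minkowski's second theorem as follows. Suppose the volume of a symmetric convex body in dimension $l$ is comparable to the covolume of a lattice. Then the successive minima satisfy $\mu_1\ll1\ll\mu_l\ll\mu_1^{1-l}$. Moreover the lattice has a basis of norm $\ll\mu_l$, and its covering radius is $\ll\mu_l$.

The space $W$ is the kernel of $u\mapsto\pi u\wedge\pi w$, an integral linear map with coefficients $O(Q)$. So $W\cap\Z^N$ has a basis of vectors of length at most $Q^{O(1)}$. Since $\prod_\iota|\pi_\iota\beta|\ge1$ for nonzero integer $\beta$, \eqref{ratio} gives
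\begin{equation}\label{liou}
|b(\beta)|=Q^{O(1)}\quad\text{for nonzero }\beta\in W\cap\Z^N\text{ with }|\beta|\le Q^{O(1)}.
\end{equation}
For $t\ge Q$ let $\chi(t)=\min\{|b(\beta)|:\beta\in W\cap\Z^N,\ 0<h(\beta)\le t\}$. The functions in $W$ are constant multiples of $w$, so
\begin{equation}\label{shield}
\psi_x(t)\le2\chi(t)\,|x-x_0|\qquad(t\ge Q,\ |x-x_0|\le Q^{-2}).
\end{equation}
All bridges before \S\ref{hard} have $v=w$ and $y=x_0$. For them $|u^{(i)}-u|\le T^{3n/A}$, which is negligible.

\subsection{Type I}
Choose an echelon basis $(\beta_j)_{j\in J}$ of $W$, where $\beta_j$ is an integer vector of length at most $Q^{O(1)}$ whose last nonzero coordinate has index $j$. In type I all indices in $J$ are light. Put
$$j_0=\min J,\qquad\sigma=\sigma_{j_0}<1,\qquad\mu=\sum_{j\notin J}\sigma_j\in[2,n],\qquad\eta=\frac{(1-\sigma)\sigma_n}{4n^2}.$$
Apply the pigeonhole principle to the values of $b$ on the vectors $\sum z_j\beta_j$ with integers $0\le z_j\le Q^{-O(1)}t^{\sigma_j}$. This gives $\chi(t)\le Q^{O(1)}t^{\sigma+\mu-\nu-1}$. (For $t\le Q^{O(1)}$ use $w$ itself.) By \eqref{shield},
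\begin{equation}\label{shieldI}
t^\nu\psi_x(t)\le Q^{O(1)}|x-x_0|\,T^{\mu-1+\sigma}\qquad(Q\le t\le T).
\end{equation}
In the $m$-dimensional space of vectors supported outside $J$, the body
$$|z_j|\le X^{\sigma_j},\qquad|a(z)|\le X^{1-\mu}$$
has volume $\asymp1$.

Suppose that its first minimum is at least $X^{-\eta}$. Then its covering radius is $o(X^{n\eta})$. Let $u^*$ be an integer point closest to $X^{n\eta}(X\ell+X^{1-\mu}\one)$ in the corresponding norm. Put $u=w+Mu^*$ and $T=X^{1+2n\eta/\sigma_n}$. Then $|b(u)|\asymp X^{1+n\eta}$, $\rho\asymp X^{-\mu}$, $h(u^{(i)})\le T$, and $\rho T^{\mu-1+\sigma}\ll X^{-(1-\sigma)/2}$.

Otherwise there is an integer vector $u^*\notin W$ with $h(u^*)\le X$ and $|a(u^*)|\le X^{1-\mu-\eta}$. By (N3), $a(u^*)\ne0$. Define $H\ge X$ by $|a(u^*)|=H^{1-\mu-\eta}$, and put
$$u=w+Mu^*\pm M\lceil H^\sigma\rceil\beta_{j_0}.$$
By \eqref{liou}, one choice of sign gives $|b(u)|\ge Q^{-O(1)}H^\sigma$. All $h(u^{(i)})$ are bounded by some $T=Q^{O(1)}H$, and $\rho T^{\mu-1+\sigma}\le Q^{O(1)}H^{-\eta}$.

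In both cases these bounds and \eqref{shieldI} give (B1)--(B3) for large $A$.

\begin{proof}[Proof of Theorem \ref{plane}(i)]
Here $r=1$, so $W=\Q w$ and we are in type I. By Dirichlet's theorem and (N3), there are integers $p$ and $1\le q\le X$ with $0<|qx_0-p|\le1/X$. Put
$$H=|x_0-p/q|^{-1/2}\ge\max(q,X^{1/2}),\qquad u=w+M\lfloor H/q\rfloor(-p,q,0).$$
Then $|b(u)|\asymp H$, $\rho\asymp H^{-2}$, and $h(u^{(i)})\le T$ for some $T\asymp H$. For $|x-x_0|\le2\rho$ and $Q\le t\le T$ we have $\psi_x(t)\le|w(x)|\ll QT^{-2}$. So this is a bridge even for the value of $c_0$ defined by $\nu+c_0=2-3/A$. Proposition \ref{scheme} gives $\om(\cS)\ge2s_1(2-3/A)$. Let $A\to\infty$.
\end{proof}

\subsection{Type II: two conditions}
Put $W_1=W\cap\Gamma_1$ and $\theta=\Theta(w,x_0)$. Fix a nonzero integer vector $\beta\in W_1$ of length at most $Q^{O(1)}$. By \eqref{liou} and (N2), $Q^{-O(1)}\le\theta\le Q^{-\gamma}$.

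Let $E$ be the orthogonal complement of $W_1$ in $\R\Gamma_1$. Since $\Gamma=\Gamma_1+W$, we have $\R^N=\R W\oplus E$, with projections of norm at most $Q^{O(1)}$. Let $\Lambda\subset E$ be the projection of $\Z^N$, and let $1/D=Q^{O(1)}$ be its covolume. Every point of $\Lambda+\R W$ can be moved into $\Z^N$ by a vector of $\R W$ of length at most $Q^{O(1)}$. The functional $a$ vanishes on $W$ and has norm $\asymp1$ on $E$.

The light coordinates are coordinates on $W/W_1$. Give $\R W$ the product of the Euclidean measure on $\R W_1$ and the Lebesgue measure in these coordinates. Then $W\cap\Z^N$ has covolume $D$. For $t\ge Q^{O(1)}$ and $0<\delta\le\theta t/4$, the body $\{z\in\R W:h(z)\le t,\ |b(z)|\le\delta\}$ has volume $\asymp t^\kappa\delta/\theta$. Indeed, any admissible values of the light coordinates are attained by a vector of $\R W$ of length $o(\theta t)$, the norm of $b$ on $\R W_1$ is $\theta$, and $\dim W_1-1+\sum_{\sigma_j<1}\sigma_j=\kappa$. By Minkowski's theorem, $\chi(t)\ll\theta Dt^{-\kappa}$ for these $t$. Using $w$ for smaller $t$, we obtain from \eqref{shield} that
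\begin{equation}\label{shieldII}
t^\nu\psi_x(t)\ll\theta D\,|x-x_0|\,H^m\qquad(Q\le t\le H,\ H\ge X^{1/(2n)}).
\end{equation}

The construction depends on which of the following hold for all $t\in[X,X^{3/2}]$:
\begin{itemize}
\item[(L)] $|a(z)|\ge Q^{-C_1}t^{1-m}$ for all $z\in\Z^N\smallsetminus W$ with $|z|\le t$;
\item[(W)] $\chi(t)\ge Q^{-C_2}t^{-\kappa}$.
\end{itemize}

\subsection{Condition (L) fails}\label{Lfails}
For $z\in\Z^N\smallsetminus W$ with $|z|\le t$, put $\delta_\iota=|\pi_\iota z\wedge\pi_\iota w|$. Then $\delta_\iota\ll Qt$ and $\Pi:=(\prod_\iota\delta_\iota)^{1/k}\ge1$.

If $d=2$, then $m=k$ and $\delta_\id\asymp|a(z)b(w)|$, so $|a(z)|\gg Q^{-m}t^{1-m}$. Taking $C_1>n$, we see that {\sl for $d=2$ condition {\rm(L)} holds, even for all $t\ge X$}.

So let $d\ge3$, and let $z,t$ violate (L). By (N3), $\epsilon:=|a(z)|/\delta_\id>0$. Since $m=k(d-1)\ge2k$, we have
$$\epsilon\Pi^m\ll|a(z)|(Qt)^{m-1}\le Q^{m-1-C_1},\qquad
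\epsilon\le\epsilon\Pi^k\ll|a(z)|(Qt)^{k-1}=o(1/X).$$
Put $C=C_1-n$ and
$$R=\max\big(Q,\epsilon^{-1/(2mA)}\big),\qquad H=(\epsilon R^C)^{-1/m}.$$
Then $R^A\le\epsilon^{-1}\le R^{2mA}$, so $R^{A/(2n)}\le H\le R^{2A-C/m}$. Also $H\ge\Pi$. For $R=Q$ this follows from the bound on $\epsilon\Pi^m$. For $R>Q$ it follows from $H=R^{2A-C/m}\ge Q^2t$.

By Dirichlet's unit theorem there is $\lambda\in\mathcal O_K$, a unit times $\lfloor H/\Pi\rfloor$, with $|\iota\lambda|\delta_\iota\asymp H$ for all $\iota$. Since $\Gamma_1+Kw=K\Gamma$, Cramer's rule gives an integer $1\le q\le Q^{O(1)}$ and $u^*\in\Gamma_1\cap\Z^N$ with
$$\pi u^*\wedge\pi w=q\lambda\,\pi z\wedge\pi w,\qquad|u^*|\le Q^{O(1)}H.$$
Then $u^*-q\lambda z\in Kw$, so $|a(u^*)|\asymp q\epsilon H$. By \eqref{liou} there is an integer $|p|\le Q^{O(1)}H$ such that
$$u=w+Mu^*+Mp\beta\quad\text{satisfies}\quad|b(u)|\asymp HR^{-3}.$$
All $h(u^{(i)})$ are bounded by some $T$ with $H\le T\le Q^{O(1)}H$. We have $\rho\asymp q\epsilon R^3$, and so $\theta D\rho T^m=R^{O(1)-C}$. Fix $C_1$ so large that this is at most $R^{-2}$ and that $T\le R^{2A}$. Then (B1) holds, and (B3) follows from \eqref{shieldII}.

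Finally, $|\pi_\id u^{(i)}\wedge\pi_\id w|\gg H$, so $|\pi_\id u^{(i)}|\gg H/Q$. By \eqref{ratio}, $\Theta(u^{(i)},x_0)\ll R^{-2}$. Since $T^{2\gamma}\le R$, this gives (B2).

\subsection{Condition (L) holds and (W) fails}\label{Wfails}
For $t\in[X,X^{3/2}]$, the body
$$\cB_t=\{z\in E:|z|\le t,\ |a(z)|\le t^{1-m}/D\}$$
has volume $\asymp1/D$. By (L), all its minima with respect to $\Lambda$ are $Q^{O(1)}$. Call $z\in\R^N$ {\sl $t$-small} if
$$|z|\le Q^{O(1)}t,\qquad|a(z)|\le Q^{O(1)}t^{1-m},\qquad|z_j|\le Q^{O(1)}\text{ for light }j.$$
Thus $\Lambda$ has a basis which lifts to $t$-small integer vectors. Consequently
\begin{equation}\label{fill}
\text{every point of $\R^N$ differs from a point of $\cC$ by a $t$-small vector.}
\end{equation}
From now on $z^*$ is the vector given by Lemma \ref{target} at $x_0$ with parameter $1/Q$. If $T\le X^2$, then $T^{2\gamma}\le Q$, and for $u\in\Gamma$
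\begin{equation}\label{aim}
|u-Tz^*/2|\le Q^{-B-1}T\ \Longrightarrow\ \Theta(u,x_0)\le T^{-2\gamma},\ \ |b(u)|\ge Q^{-B}T/4.
\end{equation}

Suppose that (W) fails at $t_0$. Put $T=Q^Ct_0$, with a new constant $C$. Apply \eqref{fill} to $Tz^*/2+Q^{C'}t_0^{1-m}\one$, where $C'$ exceeds the exponents in \eqref{fill}. We get $u\in\cC$ with $|a(u)|\asymp Q^{C'}t_0^{1-m}$. For large $C$, all $u^{(i)}$ satisfy the hypothesis of \eqref{aim} and have height at most $T$, and $\rho=Q^{O(1)-C}t_0^{-m}$. So (B1) and (B2) hold.

Fix $C$ so large that $\rho\le t_0^{-m}$ and $\theta D\rho t_0^m\le Q^{-2}$. Then (B3) for $t\le t_0$ follows from \eqref{shieldII}. For $t_0\le t\le T$, \eqref{shield} gives
$$t^\nu\psi_x(t)\le4T^\nu\rho\,\chi(t_0)\le4Q^{nC-C_2}.$$
We fix $C_2=nC+2$, and (B3) follows.

\subsection{Both conditions hold}\label{hard}
We need a standard quantitative form of Kronecker's theorem.

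\begin{lemma}\label{kron}
Let $\alpha,Y_*\in\R^l$ and $S,P>0$. Suppose that $Y_*$ is orthogonal to every $Z\in\Z^l$ with $|Z|\le P$ and $|Z\cdot\alpha|\le1/S$. Then $Y_*+\tau\alpha+Y_1\in\Z^l$ for some $|\tau|\ll_lS$ and $|Y_1|\ll_l1/P$.
\end{lemma}

\begin{proof}
Consider the norm with unit ball $\{\tau\alpha+Y:|\tau|\le S,\ |Y|\le1/P\}$. Its dual norm is $\|Z\|^*=S|Z\cdot\alpha|+|Z|/P$. By Mahler's theorem \cite[Ch.~VIII]{Ca}, $\Z^l$ has dual bases $(G_i)$, $(Z_i)$ with $\|G_i\|\,\|Z_i\|^*\ll_l1$. In $Y_*=\sum(Z_i\cdot Y_*)G_i$, a coefficient can be nonzero only if $\|Z_i\|^*>1$, and then $\|G_i\|\ll_l1$. Round the coefficients.
\end{proof}

Define norms on $\R^N$ and on $\R W$ by
$$\|z\|=\max\big(|z|/X,\ X^{m-1}|a(z)|\big),\qquad
\|z\|_W=\max\big(\max_j|z_j|X^{-\sigma_j},\ X^\kappa|b(z)|\big).$$
Let $p_1,\dots,p_m$ be $X$-small integer vectors lifting a basis of $\Lambda$. Let $p_i^*$ be the corresponding coordinates on $\R^N/\R W$. By (W) and the volume computation above, $W\cap\Z^N$ has a basis $q_1,\dots,q_r$ with $\|q_j\|_W\le Q^{O(1)}$. Let $q_j^*$ be the corresponding coordinates. By Cramer's rule, $|p_i^*(z)|\le Q^{O(1)}\|z\|$ and $|q_j^*(z)|\le Q^{O(1)}\|z\|_W$.

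A real $m\times r$ matrix $Y$ defines a map $\R^N\to\R W$, vanishing on $W$, by $Yz=\sum Y_{ij}p_i^*(z)q_j$. It satisfies
\begin{equation}\label{op}
\|Yz\|_W\le Q^{O(1)}|Y|\,\|z\|.
\end{equation}
Write $\beta=\sum e_jq_j$ with $e\in\Z^r$. We may assume that $|e_1|=\max|e_j|$. By \eqref{liou}, $|e_1|=Q^{O(1)}X^\kappa$. Define the matrix $\alpha$ by
$$\alpha_{ij}=X^{m-1}a(p_i)e_j/e_1,\qquad\text{so that}\qquad\alpha z=X^{m-1}a(z)\beta/e_1.$$

\smallskip
{\sl Step 1: using the small angle.} There is an $X$-small $\hat v\in\Z^N\smallsetminus W$ with
\begin{equation}\label{early}
|b(\hat v)|=Q^{O(1)}X,\qquad
\theta D\,\Big|\frac{a(\hat v)}{b(\hat v)}\Big|\,|\hat v|^m\ll\theta^{1/m}.
\end{equation}
Let $\mu_1$ and $\mu_m$ be the first and last minima of $\cB_X$. We give two candidates.

Take a nonzero point of $\Lambda\cap\mu_1\cB_X$. Add to it a vector of $\R W_1$ of length $\mu_1X$ so as to make $|b|\ge\theta\mu_1X$, and move the sum into $\Z^N$. For this candidate, the left side of the inequality in \eqref{early} is $\ll\mu_1^m$.

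Alternatively, multiply $\mu_m(X\ell+X^{1-m}D^{-1}\one)$ by a large constant and approximate the result by an integer vector, using the covering radius of $\cB_X$. This candidate has $|b(\hat v)|\asymp|\hat v|\asymp\mu_mX$ and $|a(\hat v)|\asymp\mu_mX^{1-m}/D$. So the left side is $\ll\theta\mu_m^m\ll\theta\mu_1^{-m(m-1)}$.

The smaller of the two bounds is at most $\theta^{1/m}$, which proves \eqref{early}. By (L), we also have $|a(\hat v)|=Q^{O(1)}X^{1-m}$.

\smallskip
{\sl Step 2: approximate relations.} Put $\varepsilon=\frac12\big(1-\frac{\kappa}{m-1}\big)$, which lies in $(0,\frac12]$ by \eqref{kappa}, and put $S=X^{\kappa+1-\varepsilon}$. Let $\cR(P)$ be the real span of the integer matrices $Z$ with $|Z|\le P$ and $|Z\cdot\alpha|\le1/S$. These spaces increase with $P$. So there is $P=Q^{(4nC_3)^i}$, with $0\le i\le mr$, such that
$$\cR:=\cR(P)=\cR(\Delta^{4n}),\qquad\text{where }\Delta=P^{C_3}.$$
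(This kind of stabilization is familiar from the factorization theorem of Green and Tao \cite{GT}.) Below, exponents $O(1)$ do not depend on $C_3$. For large $A$, $\Delta$ is an arbitrarily small power of $X$. By Cramer's rule, an integer matrix $Z\in\cR$ with $|Z|\le P^{O(1)}$ satisfies $|Z\cdot\alpha|\le P^{O(1)}/S$. We claim that
\begin{equation}\label{codim}
\dim\cR^\perp>r.
\end{equation}

First, $\cR$ contains no nonzero matrix supported in the first column. Otherwise it would contain an integral one, $Z$, of norm at most $P^{O(1)}$. Then $z=\sum Z_{i1}p_i$ would satisfy $|z|\le P^{O(1)}X$ and $X^{m-1}|a(z)|\le P^{O(1)}/S$, contrary to (L). Hence $\dim\cR^\perp\ge m\ge r$.

Suppose that $\dim\cR^\perp=m=r$. Then $d=2$, and the matrices supported in the first column form a complement to $\cR$. Decompose the matrix units of the first row accordingly. We find an integer $1\le q\le P^{O(1)}$ and integer combinations $p'_1,\dots,p'_r$ of the $p_i$, with coefficients at most $P^{O(1)}$, such that for $z\in\Z^r$ the vector $p(z)=\sum z_jp'_j$ satisfies
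\begin{equation}\label{rel}
X^{m-1}\Big|a(p(z))-q\,a(p_1)\frac{z\cdot e}{e_1}\Big|\le P^{O(1)}|z|/S.
\end{equation}

The vectors $p'_j$ are independent. If not, $p(z)=0$ for some integer $z\ne0$ with $|z|\le P^{O(1)}$. Then \eqref{rel} and (L) give $|z\cdot e|\le P^{O(1)}X^{\varepsilon-1}$, so $z\cdot e=0$. Thus the functional $\sum z_jq_j^*$, which is integral on $W\cap\Z^N$, vanishes at $\beta$. But $W\cap\Z^N$ has a basis of vectors $\beta'$ of length at most $Q^{O(1)}$, and for each of them
$$\|\beta'-b(\beta')\beta/b(\beta)\|_W\le Q^{O(1)}X^{-\sigma_n}.$$
So the functional vanishes at every $\beta'$, which is absurd.

By the pigeonhole principle there is an integer $z\ne0$ with $z\cdot e=0$ and $|z|\le Q^{O(1)}X^{\kappa/(m-1)}$. Then $p(z)\notin W$ and $|p(z)|\le P^{O(1)}|z|X$. Since $d=2$, (L) holds at this height by \S\ref{Lfails}, and it gives $X^{m-1}|a(p(z))|\ge P^{-O(1)}|z|^{1-m}$. Comparing with \eqref{rel}, we get
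$$S\le P^{O(1)}|z|^m\le P^{O(1)}X^{\kappa+1-2\varepsilon}.$$
This contradiction proves \eqref{codim}.

The equation $Y\hat v=0$ imposes $r$ linear conditions on $Y$. So there is a nonzero integer matrix $Y_0\in\cR^\perp$ with $Y_0\hat v=0$ and $|Y_0|\le P^{O(1)}$. Choose $i_0$ with $Y_0p_{i_0}\ne0$. By \eqref{op} and (W),
\begin{equation}\label{slope}
|b(Y_0p_{i_0})|\ge P^{-O(1)}X^{-\kappa}.
\end{equation}

\smallskip
{\sl Step 3: a nearly tangent form.} Put $T=\Delta X$ and
$$\omega(z)=b(z)-\frac{b(\hat v)}{a(\hat v)}\,a(z).$$
Then $\omega=b$ on $W$, and $|\omega(z)|\le Q^{O(1)}X\|z\|$. For large $C_3$ we construct $\hat u\in\cC$ such that
\begin{gather}
|\hat u-Tz^*/2|\le Q^{-B-2}T,\quad\|\hat u\|\le Q^{O(1)}\Delta,\quad
|\hat u_j|\le Q^{O(1)}X^{\sigma_j}\ (j\text{ light}),\label{u1}\\
|\omega(\hat u)|\le Q^{O(1)}X^{-\kappa},\qquad
|b(Y_0\hat u)|\ge P^{-O(1)}\Delta X^{-\kappa}.\label{u2}
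\end{gather}
Start with the real vector
$$\frac T2\Big(z^*+b(z^*)\frac{a(\hat v)}{b(\hat v)}\one\Big)\pm
Q^{-C}\Delta\Big(p_{i_0}-\omega(p_{i_0})\frac{\beta}{b(\beta)}\Big),$$
where $C=O(1)$ is such that the second term has length at most $Q^{-B-3}T$. This vector lies in $\ker\omega$ and satisfies \eqref{u1}. By \eqref{slope}, it satisfies \eqref{u2} for one choice of sign. Use \eqref{fill} to move it to a point $u^\circ\in\cC$; then $|\omega(u^\circ)|\le Q^{O(1)}X$. To get $\hat u$, add to $u^\circ$ a vector of $M(W\cap\Z^N)$ which is within $Q^{O(1)}$ of $-\omega(u^\circ)\beta/b(\beta)$ in the norm $\|\cdot\|_W$. These corrections have $\|\cdot\|$-norm at most $Q^{O(1)}$, and they change $b(Y_0\,\cdot)$ by at most $P^{O(1)}X^{-\kappa}$. So \eqref{u1} and \eqref{u2} hold for large $C_3$.

\smallskip
{\sl Step 4: matching the zeros.} By \eqref{u2} there is a real $\lambda$ with $|\lambda|\le P^{O(1)}/\Delta$ and
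$$\omega(\hat u)+\lambda\,b(Y_0\hat u)=\Delta^{-2n}X^{-\kappa}.$$
Apply Lemma \ref{kron} to $\lambda Y_0/M$. We get an integer matrix, divisible by $M$, of the form
$$Y=\lambda Y_0+\tau\alpha+Y_1,\qquad|\tau|\ll S,\quad|Y_1|\ll\Delta^{-4n}.$$
Define
$$v=\hat v+Y\hat v\in\Z^N,\qquad u=\hat u+Y\hat u\in\cC.$$
Each vector $\tau\alpha z$ lies in $\R\Gamma_1$ and has length at most $Q^{O(1)}X^{1-\varepsilon}\|z\|$. Together with \eqref{op} and $Y_0\hat v=0$, this gives
$$|(Y\hat v)_j|\le\Delta^{-1}X^{\sigma_j},\qquad|(Y\hat u)_j|\le P^{O(1)}X^{\sigma_j}\qquad(0\le j\le n).$$
We now fix $C_3$ large. Then $a(v)=a(\hat v)$, $|b(v)|\asymp|b(\hat v)|$ and $h(v)\le2|\hat v|$. Moreover every $u^{(i)}=u+iMv$ has height at most $T$ and satisfies the hypothesis of \eqref{aim}. This proves (B2).

Consider $\phi=u-\frac{a(u)}{a(v)}v$. It has $a(\phi)=0$ and $|\phi|\le Q^{O(1)}\Delta X$. In the formula
$$b(\phi)=\omega(\hat u)+b(Y\hat u)-\frac{a(\hat u)}{a(\hat v)}\,b(Y\hat v),$$
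the terms containing $\alpha$ cancel. Those containing $Y_1$ contribute at most $Q^{O(1)}\Delta^{1-4n}X^{-\kappa}$. Hence $b(\phi)\asymp\Delta^{-2n}X^{-\kappa}$.

The function $v$ has a zero $y$ with $|y-x_0|\asymp|a(\hat v)/b(\hat v)|=Q^{O(1)}X^{-m}$. Since $\kappa<m-1$, we have $|\phi|\,|y-x_0|=o(b(\phi))$. By Taylor's formula,
$$|u(y)|=|\phi(y)|\asymp b(\phi)\,|y-x_0|=Q^{O(1)}\Delta^{-2n}X^{-\nu}.$$
By \eqref{aim}, $|u'(y)|=Q^{O(1)}\Delta X$. So $\rho=Q^{O(1)}\Delta^{-2n-1}X^{-\nu-1}$, and (B1) holds.

Let $|x-y|\le2\rho$, so that $|x-x_0|\asymp|y-x_0|$. For $Q\le t\le2|\hat v|$, \eqref{shieldII} and \eqref{early} give
$$t^\nu\psi_x(t)\ll\theta^{1/m}\le Q^{-\gamma/n}.$$
For $2|\hat v|\le t\le T$ we use $v$:
$$t^\nu\psi_x(t)\le T^\nu|v(x)|\ll T^\nu|v|\rho\le Q^{O(1)}\Delta^{-n}\le1/Q.$$
Since $T^{c_0}\le X^{2c_0}=Q^{\gamma/(2n)}$, this proves (B3).

\smallskip
Thus every node of large height has a bridge. For given $\bs$ there are finitely many possibilities for $k$, $d$ and $J$, so $A$ and $c_0$ depend only on $\bs$. Proposition \ref{scheme} gives Theorem \ref{main} with $c(\bs)=ns_1c_0$. \qed

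\section{Upper bounds}

\begin{proof}[Proof of Proposition \ref{exc}]
Let $K$ be the field of definition, of degree $k$. In case (i) put $s=s'=1/n$ and parametrize the line by a nonconstant coordinate $x$. In both cases $(k-1)s+ks'=1$. A nonzero integer form restricts to a nonzero function $\alpha+\beta x$, where $\alpha,\beta$ lie in a fixed fractional ideal of $K$.

Suppose that the point with parameter $x$ is totally irrational and $\bs$-singular. Given $\varepsilon>0$, for all large $t$ there is a form with
$$0<|\alpha_t+\beta_tx|\le\varepsilon/t,\qquad|\iota\alpha_t|\ll t^s,\qquad|\iota\beta_t|\ll t^{s'}$$
for all embeddings $\iota$. The number $\alpha_t\beta_{2t}-\alpha_{2t}\beta_t$ is $O(\varepsilon t^{s'-1})$, and its other conjugates are $O(t^{s+s'})$. So its norm is $O(\varepsilon)$, and it vanishes if $\varepsilon$ is small.

Hence the pairs $(\alpha_t,\beta_t)$, with $t$ a large power of $2$, are proportional. If $\beta_t\ne0$, then $|\alpha_t+\beta_tx|\asymp|\beta_t|\gg t^{-(k-1)s'}$. If $\beta_t=0$, then $|\alpha_t|\gg t^{-(k-1)s}$. Both contradict the bound $\varepsilon/t$.
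\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}(ii)]
The lower bound follows from part (i). For the upper bound we count chains of rational points, in the spirit of the coverings used by Bugeaud, Cheung and Chevallier \cite{BCC}. We may assume that $\cS$ is the graph of $F$ over a compact interval and that $\beta$ is bounded. Put $\sigma=s_2/s_1\le1/2$. In this proof the height of $u\in\Z^3$ is $\max(|u_1|,|u_2|^{1/\sigma})$.

Fix $\varepsilon>0$. Suppose that $(x,y)=(x,F(x)+\beta)$ is totally irrational, and that for all large $t$ some nonzero $u$ of height at most $t$ satisfies $|u_0+u_1x+u_2y|\le t^{-2-\varepsilon}$. We must show that such $\beta$ form a null set.

Take the sequence of best approximating forms for this height. Two consecutive forms, of large heights $Y<X$, are independent, and their values are at most $X^{-2-\varepsilon}$ in modulus. Their cross product shows that the primitive vector $v=(q,p,p')$ orthogonal to both, with a suitable sign, satisfies
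\begin{equation}\label{cross}
0<q\le2XY^\sigma,\qquad|qx-p|\le2X^{\sigma-2-\varepsilon},\qquad|qy-p'|\le2X^{-1-\varepsilon}.
\end{equation}
Since $x\notin\Q$, the vector $v$ changes infinitely often. Starting as late as we wish, list its successive values $v_i=(q_i,p_i,p_i')$, $i\ge1$. Let $w_i$, of height $X_i$, be the form at which $v$ changes to $v_i$. Thus $w_{i+1}$ is orthogonal to $v_i$ and $v_{i+1}$. Using the first and the last pair of forms belonging to $v_i$, we see that \eqref{cross} holds for $v_i$ with $Y=X_i$ and $X=X_{i+1}$.

We have $q_{i+1}>q_i$. Otherwise, by \eqref{cross}, the last two coordinates of $v_i\times v_{i+1}$ would be $O(X_{i+1}^{\sigma-\varepsilon})$ and $O(X_{i+1}^{2\sigma-1-\varepsilon})$. This is impossible for a nonzero integer multiple of $w_{i+1}$.

Fix $v_1$ and the dyadic sizes of $X_2,\dots,X_{l+1}$ and $q_2,\dots,q_l$. If a symmetric convex planar body contains two independent lattice vectors, then the number of lattice points in it is $O(\text{area}/\text{covolume})$. Write $X=X_{i+1}$. Given $v_i$, this fact leaves $O(X^{1+\sigma}/q_i)$ choices for $w_{i+1}=(u_0,u_1,u_2)$. Both $v_i$ and $v_{i+1}$ lie in the region
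$$|q|\ll q_{i+1},\quad\Big|\frac{qp_i}{q_i}-p\Big|\ll\frac{q_{i+1}}{q_i}X^{\sigma-2-\varepsilon},\quad
\Big|\frac{qp'_i}{q_i}-p'\Big|\ll\frac{q_{i+1}}{q_i}X^{-1-\varepsilon}.$$
The lattice $\Z^3\cap w_{i+1}^\perp$ has covolume $|u_1|$ in the coordinates $(q,p')$ and $|u_2|$ in the coordinates $(q,p)$. Since $|u_1|=X$ or $|u_2|=X^\sigma$, there are $O(q_{i+1}^2q_i^{-1}X^{-2-\varepsilon})$ choices for $v_{i+1}$. Multiplying these bounds, the number of possible $v_l$ is at most
$$C^lq_l^2\prod_{i=2}^lX_i^{\sigma-1-\varepsilon}$$
for some constant $C$.

By \eqref{cross}, each $v_l$ confines $\beta$ to an interval of length $O(X_{l+1}^{-1-\varepsilon}/q_l)$. Since $q_l\le2X_{l+1}X_l^\sigma$ and $2\sigma\le1$, the total length of these intervals is $\ll C^l\prod_{i=2}^{l+1}X_i^{-\varepsilon}$. Each $q_i$ has $O(\log X_{i+1})$ possible dyadic sizes. We may assume that all $X_i$ exceed a large constant, and then the sum over all dyadic sizes is $O(2^{-l})$. Let $l\to\infty$ and take the union over the countably many $v_1$.
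\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} N.~Bhardwaj and L.~van den Dries, \textit{On the Pila--Wilkie theorem}, Expo. Math. {\bf 40} (2022), 495--542; {\tt arXiv:2010.14046}.

\bibitem{BCC} Y.~Bugeaud, Y.~Cheung and N.~Chevallier, \textit{Hausdorff dimension and uniform exponents in dimension two}, Math. Proc. Cambridge Philos. Soc. {\bf 167} (2019), 249--284.

\bibitem{Ca} J.\,W.\,S.~Cassels, \textit{An Introduction to the Geometry of Numbers}, Springer, Berlin, 1959.

\bibitem{DT} S.~Datta and N.~Tamam, \textit{On weighted singular vectors for multiple weights}, {\tt arXiv:2409.17105} (2024).

\bibitem{DS} H.~Davenport and W.\,M.~Schmidt, \textit{Approximation to real numbers by algebraic integers}, Acta Arith. {\bf 15} (1969), 393--416.

\bibitem{GT} B.~Green and T.~Tao, \textit{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) {\bf 175} (2012), 465--540.

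\bibitem{Ha} J.~Harris, \textit{Algebraic Geometry: A First Course}, Springer, New York, 1992.

\bibitem{Kh} A.\,Ya.~Khintchine, \textit{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo {\bf 50} (1926), 170--195.

\bibitem{KP} T.~Kim and J.~Park, \textit{Weighted singular vectors in common-base self-similar sets}, {\tt arXiv:2608.15845} (2026).

\bibitem{KMWW} D.~Kleinbock, N.~Moshchevitin, J.\,M.~Warren and B.~Weiss, \textit{Singularity, weighted uniform approximation, intersections and rates}, {\tt arXiv:2409.15607} (2024).

\bibitem{KMW} D.~Kleinbock, N.~Moshchevitin and B.~Weiss, \textit{Singular vectors on manifolds and fractals}, Israel J. Math. {\bf 245} (2021), 589--613; {\tt arXiv:1912.13070}.

\bibitem{Mo} N.~Moshchevitin, \textit{Approximation to a real number and its cube by rational numbers}, {\tt arXiv:2611.35899} (2026).

\bibitem{PW} J.~Pila and A.\,J.~Wilkie, \textit{The rational points of a definable set}, Duke Math. J. {\bf 133} (2006), 591--616.

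\bibitem{R1} D.~Roy, \textit{Approximation simultan\'ee d'un nombre et de son carr\'e}, C. R. Math. Acad. Sci. Paris {\bf 336} (2003), 1--6.

\bibitem{R2} D.~Roy, \textit{Rational approximation to real points on conics}, Ann. Inst. Fourier {\bf 63} (2013), 2331--2348.

\bibitem{Sc} A.~Schinzel, \textit{On Hilbert's irreducibility theorem}, Ann. Polon. Math. {\bf 16} (1965), 333--340.

\bibitem{SY} N.\,A.~Shah and P.~Yang, \textit{Equidistribution of expanding degenerate manifolds in the space of lattices}, {\tt arXiv:2112.13952} (2021).

\bibitem{SW} R.~Shi and B.~Weiss, \textit{Invariant measures for solvable groups and Diophantine approximation}, Israel J. Math. {\bf 219} (2017), 479--505.

\end{thebibliography}
\end{document}
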